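\documentclass[runningheads,a4paper]{llncs}

\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{colonequals}
\usepackage{enumitem}
\usepackage[breaklinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\inc}{I}

\begin{document}

\title{Tight bounds for covering lattice points by subspaces and\\ new exponents for point-hyperplane incidences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Covering lattice points and new exponents for point-hyperplane incidences}
\institute{}
\maketitle

\begin{abstract}
Let $\Lambda$ be a $d$-dimensional lattice and let $K$ be a convex body symmetric about the origin whose last successive minimum is at most a constant smaller than $1$.
For every $k$, we determine up to a constant factor how many $k$-dimensional linear subspaces are needed to cover $\Lambda\cap K$, by showing that an upper bound of Balko, Cibulka, and Valtr is always tight.

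We also improve both the lower and the upper bound on the maximum number of incidences between $n$ points and $m$ hyperplanes in $\R^d$ with no $K_{r,r}$ in the incidence graph.
For some $r=r(d)$, we construct configurations with $\Omega((mn)^{1-2/(d+4)})$ incidences if $d$ is even and with $\Omega((mn)^{1-2d/(d^2+4d-1)})$ incidences if $d$ is odd.
This increases the best known exponent for every $d\ge4$.
In the other direction, we show that the bound $O((mn)^{1-1/(d+1)}+m+n)$ is not tight for any $d\ge3$.
For $m=n$, we lower it from $O(n^{3/2})$ to $O(n^{25/17})$ in $\R^3$, and from $O(n^{2-2/(d+1)})$ to $O(n^{2-3.14/d})$ for large $d$, where our construction gives $n^{2-(4-o(1))/d}$.
For $n\ge m^{d-1-1/(2d-2)}$, the lower and the upper bound match.
\end{abstract}

\section{Introduction}

This paper deals with two problems studied by Balko, Cibulka, and Valtr~\cite{bcv}: covering the lattice points of a symmetric convex body by linear subspaces, and estimating the maximum number of incidences between points and hyperplanes.
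We solve the first one up to a constant factor.
In the second one, we improve the known exponents from both sides.
We begin with the notation and with an account of the earlier work.

\subsection{Preliminaries}

We write $[n]$ for $\{1,\dots,n\}$ and $\F_p$ for the field with $p$ elements.
A \emph{$k$-flat} is a $k$-dimensional affine subspace and $\aff(X)$ is the affine hull of a set $X$.
A vector from $\Z^d$ is \emph{primitive} if its coordinates have no common divisor larger than $1$.
Subscripts of $O$, $\Omega$, and $\Theta$ list the parameters on which the hidden constants may depend.
We repeatedly use Bertrand's postulate, by which the interval $(x,2x]$ contains a prime for every real $x\ge1$.

Let $\mathcal L^d$ be the set of $d$-dimensional lattices in $\R^d$ and let $\mathcal K^d$ be the set of $d$-dimensional compact convex bodies $K\subset\R^d$ with $K=-K$.
For $\Lambda\in\mathcal L^d$, $K\in\mathcal K^d$, and $i\in[d]$, the \emph{$i$th successive minimum} $\lambda_i=\lambda_i(\Lambda,K)$ is the least $\lambda>0$ for which $\lambda K$ contains $i$ linearly independent vectors from $\Lambda$.
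Thus $\lambda_1\le\dots\le\lambda_d$ and there are linearly independent vectors $v_1,\dots,v_d$ with $v_i\in\Lambda\cap\lambda_iK$.

\subsection{Covering lattice points by subspaces}

For $k\in[d-1]$, let $g_k(\Lambda,K)$ be the least number of $k$-dimensional linear subspaces whose union contains $\Lambda\cap K$.
We always assume $\lambda_d\le1$, since otherwise $\Lambda\cap K$ lies in a proper subspace.
B\'ar\'any, Harcos, Pach, and Tardos~\cite{bhpt} found the order of magnitude of $g_{d-1}(\Lambda,K)$ when $\lambda_d$ is bounded away from $1$.
Brass, Moser, and Pach~\cite[Chapter~10.2]{bmp} asked about general $k$ in the case of the $n\times\dots\times n$ grid.
The known estimates for general $k$ involve the two parameters
\[
\alpha\colonequals\min_{1\le j\le k}(\lambda_j\cdots\lambda_d)^{-1/(d-j)}
\qquad\text{and}\qquad
\beta\colonequals\min_{1\le j\le d-1}(\lambda_j\cdots\lambda_d)^{-1/(d-j)}.
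\]

\begin{theorem}[\cite{bcv}]
\label{thm:bcv}
Let $k\in[d-1]$, $\Lambda\in\mathcal L^d$, and $K\in\mathcal K^d$ with $\lambda_d\le1$.
Then $g_k(\Lambda,K)\le O_d(\alpha^{d-k})$.
Moreover, for every $\varepsilon\in(0,1)$, some subset of $\Lambda\cap K$ of size $\Omega_{d,\varepsilon}(((1-\lambda_d)\beta)^{d-k-\varepsilon})$ has $O_{d,\varepsilon}(1)$ points in every $k$-dimensional linear subspace.
\end{theorem}

For the grid we have $\alpha=\beta$.
In this case, Sudakov and Tomon~\cite{st} removed the $\varepsilon$ and obtained the answer $\Theta_d(n^{d(d-k)/(d-1)})$ to the question of Brass, Moser, and Pach.
In general, however, $\alpha$ and $\beta$ are far apart.
For instance, if $k\le d-2$, $\lambda_1=\dots=\lambda_{d-2}=1/n$, and $\lambda_{d-1}=\lambda_d=1/2$, then $\alpha\ge\sqrt n$ and $\beta\le4$.
The authors of~\cite{bcv} suspected that their lower bound could be improved.

\subsection{Point-hyperplane incidences}

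For a finite set $P$ of points and a finite set $\cH$ of hyperplanes in $\R^d$, let $\inc(P,\cH)$ be the number of \emph{incidences}, that is, of pairs $(x,H)\in P\times\cH$ with $x\in H$.
For an integer $r\ge2$, we call $(P,\cH)$ \emph{$K_{r,r}$-free} if no $r$ hyperplanes from $\cH$ have $r$ points of $P$ in common.
Let $f_{d,r}(n,m)$ be the maximum of $\inc(P,\cH)$ over all $K_{r,r}$-free pairs in $\R^d$ with $|P|\le n$ and $|\cH|\le m$.
Requiring $|P|=n$ and $|\cH|=m$ gives the same maximum, as we can add generic points and hyperplanes.
Clearly, $f_{d,r}(n,m)\ge\max\{m,n\}$.

Results of Chazelle~\cite{chazelle}, Brass and Knauer~\cite{bk}, and Apfelbaum and Sharir~\cite{as} give
\begin{equation}
\label{eq:classical}
f_{d,r}(n,m)\le O_{d,r}\left((mn)^{1-1/(d+1)}+m+n\right).
\end{equation}
For $d=2$, this is the Szemer\'edi--Trotter theorem~\cite{szt}, which is tight.
For $d\ge3$, it has been open whether~\eqref{eq:classical} is tight, and we are not aware of any improvement of it.
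Milojevi\'c, Sudakov, and Tomon~\cite{mst} proved upper bounds over arbitrary fields that agree with~\eqref{eq:classical} for some values of the parameters, for example for $m=n$ and $d$ odd.
Their bounds are attained over finite fields.

Better estimates are known under stronger assumptions.
Edelsbrunner, Guibas, and Sharir~\cite{egs} (see also~\cite{as}) obtained $O(n^{4/5}m^{3/5}+m+n)$ in $\R^3$ if no three planes share a line.
Fox, Pach, Sheffer, Suk, and Zahl~\cite{fpssz} proved the bound
\begin{equation}
\label{eq:fpssz}
O_{d,k,r,\varepsilon}\left(n^{1+\varepsilon}(m^d/n)^{(k-1)/(kd-1)}+m+n\right)
\end{equation}
in $\R^d$ if any $k$ points lie in fewer than $r$ hyperplanes.

The lower bounds go back to a construction of Brass and Knauer~\cite{bk}.
Its exponents were increased for $d\ge4$ in~\cite{bcv}, and Sudakov and Tomon removed an $\varepsilon$ from them.

\begin{theorem}[\cite{bcv,bk,st}]
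\label{thm:known}
For every $d\ge3$, there is an $r=r(d)$ such that for all positive integers $n$ and $m$,
\[
f_{d,r}(n,m)\ge
\begin{cases}
\Omega_d\left((mn)^{1-(2d+3)/((d+2)(d+3))}\right)&\text{if $d$ is odd,}\\
\Omega_d\left((mn)^{1-(2d^2+d-2)/((d+2)(d^2+2d-2))}\right)&\text{if $d$ is even.}
\end{cases}
\]
\end{theorem}

For $d\ge4$ and for the particular value $m=\Theta(n^{(3-3\varepsilon)/(d+1)})$, Sheffer~\cite{sheffer} found configurations with $\Omega((mn)^{1-2/(d+4)-\varepsilon})$ incidences.

\section{Our results}

We first show that the upper bound from Theorem~\ref{thm:bcv} is tight.
The tools used for this also lead to a construction with more incidences than in Theorem~\ref{thm:known}.
Finally, we improve~\eqref{eq:classical} in every dimension $d\ge3$.

\subsection{Covering lattice points by linear subspaces}

In the lower bound from Theorem~\ref{thm:bcv}, we replace $\beta$ by $\alpha$ and remove the $\varepsilon$.

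\begin{theorem}
\label{thm:cover}
Let $k\in[d-1]$, $\Lambda\in\mathcal L^d$, and $K\in\mathcal K^d$ with $\lambda_d\le1$.
Then there is a set $S\subseteq\Lambda\cap K$ of size $\Omega_d(((1-\lambda_d)\alpha)^{d-k})$ that has $O_d(1)$ points in every $k$-dimensional linear subspace of $\R^d$.
\end{theorem}

Every covering of $\Lambda\cap K$ covers $S$, so Theorems~\ref{thm:bcv} and~\ref{thm:cover} determine $g_k(\Lambda,K)$.

\begin{corollary}
\label{cor:cover}
Let $\eta>0$, $k\in[d-1]$, $\Lambda\in\mathcal L^d$, and $K\in\mathcal K^d$ with $\lambda_d\le1-\eta$.
Then
\[
g_k(\Lambda,K)=\Theta_{d,\eta}\Big(\min_{1\le j\le k}(\lambda_j\cdots\lambda_d)^{-(d-k)/(d-j)}\Big).
\]
\end{corollary}

For $k\ge2$, the factor $(1-\lambda_d)^{d-k}$ in Theorem~\ref{thm:cover} is best possible.
To see this, let $\Lambda=\Z^d$ and let $K$ be given by $\max_{i<d}|x_i|/n+(1-\eta)|x_d|\le1$, where $\eta\in(0,1/2)$ and $n$ is large with respect to $\eta$.
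Then $\lambda_d=1-\eta$ and $\alpha=\Theta(n)$.
The points with $x_d=\pm1$ can be covered by $O_d((\eta n)^{d-k})$ subspaces.
The points with $x_d=0$ need only $o(n^{d-k})$ subspaces, trivially if $k=d-1$ and by Theorem~\ref{thm:bcv} otherwise.

\subsection{Point-hyperplane incidences: lower bounds}

\begin{theorem}
\label{thm:lower}
For every $d\ge2$, there is an $r_0=r_0(d)$ such that for all positive integers $a,b,n,m,r$ with $a+b=d$ and $r\ge r_0$,
\[
f_{d,r}(n,m)\ge\Omega_d\left(n^{1-a/(ab+d)}\,m^{1-b/(ab+d)}\right).
\]
\end{theorem}

For $a=1$, and dually for $b=1$, this bound follows from the earlier constructions~\cite{bcv,bk}.
Taking the geometric mean of the two bounds with $\{a,b\}=\{\lfloor d/2\rfloor,\lceil d/2\rceil\}$, we get a symmetric expression.

\begin{corollary}
\label{cor:lower}
For $d\ge2$, $r\ge r_0(d)$, and all positive integers $n$ and $m$,
\[
f_{d,r}(n,m)\ge
\begin{cases}
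\Omega_d\left((mn)^{1-2d/(d^2+4d-1)}\right)&\text{if $d$ is odd,}\\
\Omega_d\left((mn)^{1-2/(d+4)}\right)&\text{if $d$ is even.}
\end{cases}
\]
\end{corollary}

The gain in the exponent over Theorem~\ref{thm:known} is $\frac{(d-3)(d+1)}{(d+2)(d+3)(d^2+4d-1)}$ for odd $d$ and $\frac{d(d-2)}{(d+2)(d+4)(d^2+2d-2)}$ for even $d$, so it is positive whenever $d\ge4$.
For even $d$, we reach Sheffer's exponent for all $m$ and $n$.

\subsection{Point-hyperplane incidences: upper bounds}

The main term of~\eqref{eq:classical} can be written both as $n(m^d/n)^{1/(d+1)}$ and as $m(n^d/m)^{1/(d+1)}$.
We bound $f_{d,r}(n,m)$ using one term of each form, with an exponent smaller than $1/(d+1)$ in both.

\begin{theorem}
\label{thm:upper}
Let $d$, $k$, and $r$ be integers with $2\le k\le d-1$ and $r\ge2$, and let $\gamma\colonequals\frac{k-1}{k(d-1)}$.
Then
\[
f_{d,r}(n,m)\le O_{d,r}\left(n\Big(\frac{m^d}{n}\Big)^{\frac{k-1}{kd-1}}
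+m\cdot\min\bigg\{m^{d-k},\Big(\frac{n^d}{m}\Big)^{\frac1{d+1+\gamma}}\bigg\}+m+n\right).
\]
\end{theorem}

This improves~\eqref{eq:classical} by a power of $mn$ whenever $d\ge3$ and $m^{1/d+\varepsilon}\le n\le m^{d-\varepsilon}$ for a fixed $\varepsilon>0$.
Outside the range $m^{1/d}\le n\le m^d$, the bound~\eqref{eq:classical} is linear and there is nothing to improve.
In $\R^3$, we obtain
\[
f_{3,r}(n,m)\le O_r\left(n^{4/5}m^{3/5}+\min\{m^2,n^{12/17}m^{13/17}\}+m+n\right).
\]

The first term in Theorem~\ref{thm:upper} is the one from~\eqref{eq:fpssz}, although we assume nothing about $k$-tuples of points.
For $k=2$, it is at least $m^{d-1}$ if and only if $n^{2d-2}\ge m^{2(d-1)^2-1}$, and it coincides with the bound from Theorem~\ref{thm:lower} for $a=1$.
This settles the problem in an unbalanced range.

\begin{corollary}
\label{cor:tight}
If $d\ge3$, $r\ge r_0(d)$, and $n\ge m^{d-1-1/(2d-2)}$, then
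\[
f_{d,r}(n,m)=\Theta_{d,r}\left(n^{(2d-2)/(2d-1)}m^{d/(2d-1)}+n\right).
\]
In particular, $f_{3,r}(n,m)=\Theta_r(n^{4/5}m^{3/5})$ for $m^{7/4}\le n\le m^3$.
\end{corollary}

In higher dimensions, a different argument saves much more in the diagonal case.

\begin{theorem}
\label{thm:high}
Let $d=d_0>d_1>\dots>d_l=0$ be integers with $l\ge2$ and $d_{l-1}\ge2$, and let $x$ be a real number with
\begin{equation}
\label{eq:condition}
x+1\ge l+\sum_{i=0}^{l-1}(d_i-d_{i+1}-1)\max\Big\{0,1-\frac{x}{d_i-1}\Big\}.
\end{equation}
Then $f_{d,r}(n,n)\le O_{d,r}(n^{2-1/(x+1)})$ for every $r\ge2$.
\end{theorem}

\begin{corollary}
\label{cor:high}
Let $\tau=3.146\ldots$ be the larger solution of $\tau=2+\ln\tau$.
For all $d\ge3$ and $r\ge2$,
\[
f_{d,r}(n,n)\le O_{d,r}\left(n^{2-1/(d/\tau+2\lceil\sqrt d\,\rceil+1)}\right).
\]
\end{corollary}

Let $r\ge r_0(d)$ and write $f_{d,r}(n,n)=n^{2-\kappa/d}$ with $n$ large.
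Up to terms that tend to $0$ as $d$ grows, the previous results place $\kappa$ between $2$ and $4$, and ours place it between $3.146$ and $4$.
We do not determine the order of magnitude of $f_{d,r}(n,n)$ for any $d\ge3$.
In particular, we do not know whether Theorem~\ref{thm:lower} with the best choice of $a$ and $b$ is tight whenever $m^{1/d}\le n\le m^d$.

Table~\ref{tab} lists the exponents in small dimensions.
Its new upper bounds come from Theorem~\ref{thm:upper} with $k=d-1$ for $d\in\{3,4\}$.
For $d=5$ and $d=6$, they come from Theorem~\ref{thm:high} with the sequences $5,3,0$ and $6,3,0$ and with $x=16/9$ and $x=15/7$, respectively.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.3}
\setlength{\tabcolsep}{5pt}
\centering
\begin{tabular}{l|c|c|c|c}
$d$&$3$&$4$&$5$&$6$\\
\hline
Upper bound~\eqref{eq:classical}&$3/2=1.5$&$8/5=1.6$&$5/3\approx1.667$&$12/7\approx1.714$\\
New upper bound&$25/17\approx1.471$&$74/47\approx1.574$&$41/25=1.64$&$37/22\approx1.682$\\
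\hline
Lower bound, Corollary~\ref{cor:lower}&$7/5=1.4$&$3/2=1.5$&$17/11\approx1.545$&$8/5=1.6$\\
Lower bound, Theorem~\ref{thm:known}&$7/5=1.4$&$49/33\approx1.485$&$43/28\approx1.536$&$73/46\approx1.587$
\end{tabular}
\medskip
\caption{Exponents of $n$ in the bounds on $f_{d,r}(n,n)$.}
\label{tab}
\end{table}

\section{Proof of Theorem~\ref{thm:cover}}
\label{sec:cover}

As in~\cite{bcv,bhpt,st}, we certify linear independence by reducing modulo a prime $p$.
In those papers, $p$ is so small that every direction in $\F_p^d$ can be lifted to $K$, and this is where $\beta$ comes from.
We allow a larger prime, count the directions that can be lifted, and intersect them with a random image of a subspace evasive set.
Such sets were constructed by Dvir and Lovett, and Sudakov and Tomon~\cite{st} used them for the grid.

\begin{theorem}[\cite{dl}; see also~{\cite[Theorem~1.3]{st}}]
\label{thm:evasive}
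For every positive integer $d$, there is a positive integer $c=c(d)$ with the following property.
For every prime $p$ and all integers $0\le j\le e\le d$, there is a set $R\subseteq\F_p^e$ of size at least $p^{e-j}/3$ with at most $c$ points in every affine subspace of dimension at most $j$.
\end{theorem}

The case $j=0$ is trivial.
In this section and in the next one, $c$ denotes the constant from Theorem~\ref{thm:evasive}.
We call a set $X\subseteq\Z^d$ \emph{$p$-separated} if its elements are nonzero modulo $p$ and any two of them are linearly independent modulo $p$.

\begin{lemma}
\label{lem:select}
Let $p$ be a prime and let $k\in[d-1]$.
Every $p$-separated set $X\subseteq\Z^d$ has a subset $S$ of size at least $|X|/(6p^{k-1})$ with at most $c$ points in every $k$-dimensional linear subspace of $\R^d$.
\end{lemma}

\begin{proof}
Take $R$ from Theorem~\ref{thm:evasive} with $e=d-1$ and $j=k-1$.
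Let $\mathcal R$ be the set of the $1$-dimensional subspaces of $\F_p^d$ spanned by the vectors $(v,1)$ with $v\in R$.
A linear subspace of dimension at most $k$ meets the hyperplane $x_d=1$ in an affine subspace of dimension at most $k-1$, so it contains at most $c$ members of $\mathcal R$.

Choose an invertible linear map $L$ of $\F_p^d$ uniformly at random, and let $S$ consist of those $x\in X$ for which $L(x\bmod p)$ spans a member of $\mathcal R$.
There are at most $2p^{d-1}$ subspaces of dimension $1$, so each $x\in X$ lies in $S$ with probability at least $1/(6p^{k-1})$.
We fix $L$ for which $S$ has the required size.

The points of $S$ in a $k$-dimensional linear subspace of $\R^d$ form an integer matrix whose minors of order $k+1$ vanish.
Hence they span a subspace of dimension at most $k$ modulo $p$.
Since they correspond to distinct members of $\mathcal R$, there are at most $c$ of them.
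\qed
\end{proof}

\begin{lemma}
\label{lem:box}
Let $d\ge2$, let $p$ be a prime, let $p>M_1\ge\dots\ge M_d\ge1$ be integers, and set $V\colonequals M_1\cdots M_d$.
Then $[M_1]\times\dots\times[M_d]$ contains a $p$-separated set of size $\Omega_d(\min\{V,p^{d-1}\})$.
\end{lemma}

\begin{proof}
Let $Y$ be the set of points $x$ of the box with $x_d>M_d/2$ and $\gcd(x_{d-1},x_d)=1$.
Euler's function satisfies $\sum_{M/2<q\le M}\varphi(q)\ge\Omega(M^2)$ for positive integers $M$, and thus
\[
|Y|\ge M_1\cdots M_{d-2}\sum_{M_d/2<q\le M_d}\varphi(q)\lfloor M_{d-1}/q\rfloor\ge\Omega(V).
\]

We count the ordered pairs of distinct points $x,y\in Y$ that are linearly dependent modulo $p$.
Fix $x_d$ and $y_d$ and let $D\colonequals\gcd(x_d,y_d)$.
For $i\in[d-1]$, the integer $e_i\colonequals x_iy_d-x_dy_i$ satisfies $|e_i|\le M_iM_d$.
It is divisible by $p$ and by $D<p$, hence by $pD$.

Suppose that $e_{d-1}=0$.
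Then the reduced fractions $x_{d-1}/x_d$ and $y_{d-1}/y_d$ are equal, so $x_d=y_d$.
It follows that $p$ divides every $x_i-y_i$ and thus $x=y$, a contradiction.
Therefore $e_{d-1}\ne0$, which gives $pD\le M_{d-1}M_d\le M_iM_d$ for every $i\in[d-1]$.

Consequently, $e_i$ has at most $3M_iM_d/(pD)$ possible values.
The value of $e_i$ determines $x_i$ modulo $x_d/D$, which leaves at most $\lceil M_iD/x_d\rceil\le3M_iD/M_d$ choices for $x_i$, and then $y_i$ is determined.
So there are at most $9M_i^2/p$ choices for $(x_i,y_i)$.
Summing over $x_d$ and $y_d$, we get at most $9^{d-1}V^2/p^{d-1}$ pairs.

All points of $Y$ are nonzero modulo $p$, so linear dependence modulo $p$ is an equivalence relation on $Y$.
By the Cauchy--Schwarz inequality, it has at least
\[
\frac{|Y|^2}{V+9^{d-1}V^2/p^{d-1}}\ge\Omega_d(\min\{V,p^{d-1}\})
\]
classes.
It remains to pick one point from each class.
\qed
\end{proof}

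We now prove Theorem~\ref{thm:cover}.
Let $N_i\colonequals1/\lambda_i$, so that $N_1\ge\dots\ge N_d\ge1$ and
\begin{equation}
\label{eq:alpha}
N_j\cdots N_d\ge\alpha^{d-j}\quad\text{for every }j\in[k].
\end{equation}
Choose linearly independent vectors $v_i\in\Lambda\cap\lambda_iK$, $i\in[d]$.
Since $K$ is convex and symmetric, the linear isomorphism $x\mapsto\sum_ix_iv_i$ maps the set $Z\colonequals\{x\in\Z^d\colon\sum_i\lambda_i|x_i|\le1\}$ into $\Lambda\cap K$.
It is thus enough to find $S$ in $Z$.

Assume first that $\lambda_d\le1/d$.
Let $q\colonequals\max\{\alpha,N_k\}$, let $p\in(q,2q]$ be a prime, and set $M_i\colonequals\lfloor\min\{N_i,q\}/d\rfloor\ge1$ for $i\in[d]$.
The box $[M_1]\times\dots\times[M_d]$ lies in $Z$.
By Lemmas~\ref{lem:box} and~\ref{lem:select}, it contains a suitable set $S$ of size $\Omega_d(\min\{V/q^{k-1},q^{d-k}\})$, where $V=M_1\cdots M_d$.
As $q\ge\alpha$, we only need to check that $V\ge\Omega_d(q^{k-1}\alpha^{d-k})$.
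If $q=N_k$, then $V\ge\Omega_d(q^{k-1}N_k\cdots N_d)$ and we apply~\eqref{eq:alpha} with $j=k$.
Otherwise $q=\alpha>N_k$.
For the least $j\in[k]$ with $N_j\le\alpha$, we then get $V\ge\Omega_d(\alpha^{j-1}N_j\cdots N_d)\ge\Omega_d(\alpha^{d-1})$ from~\eqref{eq:alpha}.

Now assume that $\lambda_d>1/d$ and let $\eta\colonequals1-\lambda_d$.
For $i\in[d-1]$, set $M_i\colonequals\lfloor\eta\min\{N_i,N_k\}/d\rfloor+1$, and let $p\in(M_k,2M_k]$ be a prime.
Note that $M_1=\dots=M_k\ge\dots\ge M_{d-1}$.
The integer points $(x_1,\dots,x_{d-1},1)$ with $0\le x_i<M_i$ form a $p$-separated subset of $Z$.
Lemma~\ref{lem:select} gives a suitable set $S$ of size $\Omega_d(M_k\cdots M_{d-1})$.
By~\eqref{eq:alpha} and $N_d<d$,
\[
M_k\cdots M_{d-1}\ge(\eta/d)^{d-k}N_k\cdots N_{d-1}\ge(\eta\alpha/d)^{d-k}/d.
\]
Theorem~\ref{thm:cover} follows.

\section{Proof of Theorem~\ref{thm:lower}}

We follow the scheme of Brass and Knauer~\cite{bk}, in which the points come from one grid and the normal vectors from another.
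In~\cite{bcv,bk,st}, the point set has few points in \emph{every} flat of a given dimension.
However, only the flats contained in one of the hyperplanes matter.
We choose the normal vectors so that the hyperplanes contain no two nearby lattice points, and this lets us keep a denser point set.

\begin{lemma}
\label{lem:normals}
For every $d\ge2$, there is a $\delta=\delta(d)\in(0,1)$ such that for every positive integer $w$ and every $b\in[d-1]$, there is a set $N\subseteq[w^{d-1}]^d$ of $\Omega_d(w^{d(d-b)})$ pairwise nonparallel vectors with the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{it:ev} Every $b$-dimensional linear subspace of $\R^d$ contains at most $c$ vectors from $N$.
\item\label{it:short} If $v\in\Z^d\setminus\{0\}$ is orthogonal to a vector from $N$, then $\|v\|_\infty>\delta w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t\colonequals w^{d-1}$ and let $q\in(w^d,2w^d]$ be a prime.
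Since $q>t$ and $q^{d-1}\ge t^d$, Lemma~\ref{lem:box} gives a $q$-separated set $X\subseteq[t]^d$ of size $\Omega_d(t^d)$.

Let $v$ be a primitive vector with $h\colonequals\|v\|_\infty\le w$, say $|v_d|=h$.
A vector $z\in[t]^d$ orthogonal to $v$ is determined by $z_1,\dots,z_{d-1}$, and these satisfy $\sum_{i<d}v_iz_i\equiv0\pmod h$.
As $v$ is primitive, this congruence has exactly $h^{d-2}$ solutions modulo $h$.
So there are at most $h^{d-2}\lceil t/h\rceil^{d-1}\le(2t)^{d-1}/h$ such vectors $z$.
At most $2d(3h)^{d-1}$ integer vectors have $\|v\|_\infty=h$.
Hence the number of $z\in[t]^d$ orthogonal to some nonzero integer vector $v$ with $\|v\|_\infty\le\delta w$ is at most
\[
\sum_{1\le h\le\delta w}2d(3h)^{d-1}(2t)^{d-1}/h\le2d(6\delta)^{d-1}t^d.
\]
This is at most $|X|/2$ if $\delta$ is small enough in terms of $d$.
We delete these vectors from $X$ and apply Lemma~\ref{lem:select} with $k=b$.
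The resulting set $N$ has size $\Omega_d(t^d/q^{b-1})=\Omega_d(w^{d(d-b)})$.
\qed
\end{proof}

We prove Theorem~\ref{thm:lower} with $r_0\colonequals c+1$.
Define positive real numbers $A$ and $B$ by
\[
n=A^{b+1}B\qquad\text{and}\qquad m=AB^{a+1}.
\]
Then $n^am^b=(AB)^{ab+d}$, so the expression in the theorem equals $mn/(AB)=nB^a=mA^b$.
If $A<1$ or $B<1$, this is less than $\max\{m,n\}$ and we are done.
Let $A,B\ge1$.

Set $w\colonequals\lfloor B^{1/d}\rfloor$ and take $N$ from Lemma~\ref{lem:normals}.
After discarding some vectors, we have $\Omega_d(B^a)\le|N|\le B^a$.
Let $s\colonequals\lfloor Aw\rfloor$, let $p\in(A/\delta,2A/\delta]$ be a prime, and take $R\subseteq\F_p^d$ from Theorem~\ref{thm:evasive} with $j=a-1$.
By averaging over the translates of $R$, we may assume that the set $P\colonequals\{x\in[s]^d\colon x\bmod p\in R\}$ has size at least
\[
s^d/(3p^{a-1})\ge\Omega_d(A^{d-a+1}B)=\Omega_d(n).
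\]
After discarding some points, we also have $|P|\le n$.
Let $\cH$ consist of all hyperplanes that meet $P$ and have a normal vector in $N$.
Every point of $P$ lies in exactly $|N|$ of them, so $\inc(P,\cH)\ge\Omega_d(nB^a)$.

We claim that $(P,\cH)$ is $K_{r_0,r_0}$-free.
Let $F$ be a nonempty intersection of $c+1$ hyperplanes from $\cH$.
Their normal vectors are distinct, so they span a subspace of dimension at least $b+1$ by~\ref{it:ev}.
Thus $\dim F\le a-1$, and the residues of the points of $P\cap F$ modulo $p$ lie in an affine subspace of $\F_p^d$ of dimension at most $a-1$.
There are at most $c$ such residues by the choice of $R$.
If two distinct points $x,y\in P\cap F$ had the same residue, then $v\colonequals(x-y)/p$ would be a nonzero integer vector orthogonal to a vector from $N$ with $\|v\|_\infty\le s/p\le\delta w$.
This contradicts~\ref{it:short}, so $|P\cap F|\le c$, as claimed.

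For $x\in P$ and $z\in N$, the number $\langle x,z\rangle$ is a positive integer not exceeding $dsw^{d-1}\le dAB$.
Hence $|\cH|\le dAB|N|\le dm$.
If $|\cH|>m$, we keep the $m$ hyperplanes with the most points of $P$, which preserves at least a $1/d$ fraction of the incidences.
This proves Theorem~\ref{thm:lower}.

\section{Proof of Theorem~\ref{thm:upper}}
\label{sec:upper}

In the rest of the paper, all hidden constants may depend on $d$ and $r$.
The idea is to find a small family of $k$-tuples of points such that every hyperplane with many points contains many of the tuples.
The tuples that lie in fewer than $r$ hyperplanes lead to the main term of~\eqref{eq:fpssz}.
Any other tuple lies in a flat that is cut out by few hyperplanes and contains fewer than $r$ points of the \emph{whole} set $P$, so we can count these tuples globally.
Adibelli and Tomon~\cite{at} recently combined simplicial partitions with a classification of incidences in a similar spirit, in order to bound the discrepancy of hyperplanes.

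We say that a hyperplane \emph{splits} a set if it contains some but not all of its points.
A hyperplane that splits a subset of a simplex intersects the simplex and does not contain it.
Matou\v{s}ek's simplicial partition theorem thus has the following consequence.

\begin{theorem}[\cite{matousek}]
\label{thm:partition}
Let $d\ge2$, let $P$ be a finite subset of $\R^d$, and let $s$ be an integer with $2\le s<|P|$.
Then $P$ can be partitioned into classes of size at least $s$ and less than $2s$ so that every hyperplane splits $O_d((|P|/s)^{1-1/d})$ of the classes.
\end{theorem}

\begin{lemma}
\label{lem:tuples}
For every $d\ge2$, there is a constant $C=C(d)$ with the following property.
Let $P$ be a set of at most $n$ points in $\R^d$, let $k\in[d]$ and $r\ge2$, and let $u\ge1$ be a real number.
Then there is a family $\cQ$ of $O(nu^{k-1})$ nonempty affinely independent subsets of $P$ such that
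\begin{enumerate}[label=(\roman*)]
\item\label{it:type} every $Q\in\cQ$ satisfies $|Q|=k$ or $|P\cap\aff(Q)|\ge r$, and
\item\label{it:many} every hyperplane $H$ contains at least $|P\cap H|/(2r)-C(n/u)^{1-1/d}-1$ pairwise disjoint sets from $\cQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s\colonequals\lceil ru\rceil$.
If $s<|P|$, we partition $P$ by Theorem~\ref{thm:partition}, and otherwise we let $P$ be the only class.
Let $\cQ$ consist of all nonempty affinely independent sets of size at most $k$ that lie in a single class and satisfy~\ref{it:type}.
Then $|\cQ|\le n(2s)^{k-1}\le O(nu^{k-1})$.

Given $H$, we choose $\lfloor|P'\cap H|/r\rfloor$ disjoint $r$-element subsets of $P'\cap H$ for every class $P'$.
This number is at least $|P'\cap H|/(2r)$ unless $0<|P'\cap H|<r$.
In the exceptional case, the deficit is less than $1$, and $P'$ is either split by $H$ or it is the only class.
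So the number of chosen sets is at least the bound in~\ref{it:many}.

Every chosen set $G$ contains a member of $\cQ$.
Indeed, either $G$ has $k$ affinely independent points, or a maximal affinely independent subset $Q$ of $G$ has fewer than $k$ points and satisfies $G\subseteq\aff(Q)$.
\qed
\end{proof}

For the rest of this section, we fix $k$ with $2\le k\le d-1$.

\begin{lemma}
\label{lem:first}
For every real $u\ge1$, we have $f_{d,r}(n,m)\le O\left(m(n/u)^{1-1/d}+nu^{k-1}+m^{d-k+1}\right)$.
\end{lemma}

\begin{proof}
Let $(P,\cH)$ be $K_{r,r}$-free with $|P|\le n$ and $|\cH|\le m$.
Take $\cQ$ from Lemma~\ref{lem:tuples} and, for every $H\in\cH$, a family $\cQ_H\subseteq\cQ$ of pairwise disjoint subsets of $H$ as in part~\ref{it:many}.
Then
\[
\inc(P,\cH)\le O\Big(m(n/u)^{1-1/d}+m+\sum_{H\in\cH}|\cQ_H|\Big).
\]
Call $Q\in\cQ$ \emph{heavy} if it lies in at least $r$ hyperplanes from $\cH$.
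The sets that are not heavy contribute at most $r|\cQ|\le O(nu^{k-1})$ to the sum.

For a heavy set $Q$, let $F(Q)$ be the intersection of all hyperplanes from $\cH$ that contain $Q$.
Since $(P,\cH)$ is $K_{r,r}$-free, $F(Q)$ contains fewer than $r$ points of $P$.
By part~\ref{it:type} of Lemma~\ref{lem:tuples}, we get $|Q|=k$ and thus $\dim F(Q)\ge k-1$.
If $Q\in\cQ_H$, then $F(Q)$ has codimension at most $d-k$ in $H$, so it is the intersection of $H$ with $d-k$ hyperplanes from $\cH$, where repetitions and $H$ itself are allowed.
For a fixed $H$, there are therefore at most $m^{d-k}$ possible flats $F(Q)$.
Each of them contains fewer than $r$ members of $\cQ_H$, as these are nonempty and pairwise disjoint.
Hence the heavy sets contribute at most $rm^{d-k+1}$.
\qed
\end{proof}

The last term in Lemma~\ref{lem:first} is too large if $m$ is close to $n$.
We reduce it by partitioning the hyperplanes.

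\begin{lemma}
\label{lem:second}
For all real $u\ge1$ and $t\in[1,m]$, we have
\[
f_{d,r}(n,m)\le O\left(m\Big(\frac{n}{ut^{1/d}}\Big)^{1-1/d}+nt^{1-1/d}u^{k-1}+m\Big(\frac mt\Big)^{d-k}\right).
\]
\end{lemma}

\begin{proof}
Let $(P,\cH)$ be $K_{r,r}$-free with $|P|=n$ and $|\cH|=m$, and set $s\colonequals\lceil rm/t\rceil$.
If $s\ge m$, then $t\le2r$ and Lemma~\ref{lem:first} suffices.
Otherwise we rotate the configuration so that no hyperplane is vertical, and we apply Theorem~\ref{thm:partition} to the points dual to $\cH$.
This partitions $\cH$ into at most $t$ classes $\cH_i$ with $r\le|\cH_i|\le4rm/t$.
If $P_i$ is the set of points of $P$ that lie in some but not all hyperplanes from $\cH_i$, then $\sum_i|P_i|\le O(nt^{1-1/d})$.

Fewer than $r$ points of $P$ lie in all hyperplanes from $\cH_i$.
Lemma~\ref{lem:first} thus gives
\[
\inc(P,\cH)\le rm+\sum_i\inc(P_i,\cH_i)
\le O\Big(\frac mt\sum_i\Big(\frac{|P_i|}{u}\Big)^{1-1/d}+u^{k-1}\sum_i|P_i|+m\Big(\frac mt\Big)^{d-k}\Big).
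\]
The lemma follows, since $\sum_i|P_i|^{1-1/d}\le t^{1/d}(\sum_i|P_i|)^{1-1/d}$ by H\"older's inequality.
\qed
\end{proof}

It remains to choose the parameters.
Lemma~\ref{lem:first} with $u\colonequals\max\{1,(m^d/n)^{1/(kd-1)}\}$ gives
\[
f_{d,r}(n,m)\le O\left(n(m^d/n)^{(k-1)/(kd-1)}+n+m^{d-k+1}\right).
\]
Let $\Delta\colonequals(n^d/m)^{1/(d+1+\gamma)}$.
If $\Delta\ge m^{d-k}$, then the last bound is the one we want.
If $\Delta\le1$, then $m\ge n^d$ and $f_{d,r}(n,m)\le O(m)$ by~\eqref{eq:classical}.
In the remaining case, we apply Lemma~\ref{lem:second} with
\[
t\colonequals m\Delta^{-1/(d-k)}\in[1,m]\qquad\text{and}\qquad u\colonequals\Delta^{\gamma/(d-k)}\ge1.
\]
The third term in Lemma~\ref{lem:second} equals $m\Delta$.
By the definition of $\gamma$, we have $\frac{k\gamma}{d-k}=\frac1{d-k}-\frac1{d-1}$.
Together with $n^d=m\Delta^{d+1+\gamma}$, this gives
\[
\Big(\frac{n}{ut^{1/d}}\Big)^d=\Delta^{d+1+\frac1{d-k}-\frac{k\gamma}{d-k}}=\Delta^{d^2/(d-1)},
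\]
so the first term equals $m\Delta$ as well.
The second term is
\[
\frac{n}{ut^{1/d}}\cdot tu^k=m\Delta^{\frac d{d-1}-\frac1{d-k}+\frac{k\gamma}{d-k}}=m\Delta.
\]
Thus $f_{d,r}(n,m)\le O(m\Delta)$, which proves Theorem~\ref{thm:upper}.

\section{Proofs of Theorem~\ref{thm:high} and Corollary~\ref{cor:high}}

By Lemma~\ref{lem:tuples}, some $k$ points lie in unexpectedly many of the hyperplanes.
We keep only these hyperplanes and project from the flat spanned by the $k$ points.
The dimension drops by $k$, while the number of points per hyperplane drops only by a constant factor.
Since Lemma~\ref{lem:tuples} is stronger in lower dimensions, it pays off to repeat this step.
Zakharov~\cite{zakharov} used a recursion of this kind for Heilbronn's problem in higher dimensions.

For a real $\Delta\ge r$, let $h_d(n,\Delta)$ be the maximum of $|\cH|$ over all $K_{r,r}$-free pairs $(P,\cH)$ in $\R^d$ such that $|P|\le n$ and every hyperplane from $\cH$ contains at least $\Delta$ points of $P$.
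We call such pairs \emph{$(n,\Delta)$-rich}.
The maximum is finite, since any $r$ points lie in fewer than $r$ hyperplanes.

\begin{lemma}
\label{lem:projection}
Let $1\le k\le d-2$ and $4r^2\le\Delta\le n$.
If $(P,\cH)$ is an $(n,\Delta)$-rich pair in $\R^d$ and all hyperplanes from $\cH$ contain a common $(k-1)$-flat $F$, then
\[
|\cH|\le4rn/\Delta+h_{d-k}(n,\Delta/(2r)).
\]
\end{lemma}

\begin{proof}
We may assume $|\cH|\ge r$, and then $|P\cap F|<r$.
For $y\in P\setminus F$, let $L_y$ be the $k$-flat $\aff(F\cup\{y\})$.
A hyperplane from $\cH$ contains $y$ if and only if it contains $L_y$.
Call $y$ \emph{crowded} if $|P\cap L_y|\ge r$.
A crowded point lies in fewer than $r$ hyperplanes from $\cH$, so at most $4rn/\Delta$ hyperplanes contain $\Delta/4$ or more crowded points.
Let $\cH'$ be the set of the other hyperplanes.
Each of them contains at least $\Delta-r-\Delta/4\ge\Delta/2$ points of $P\setminus F$ that are not crowded, and hence at least $\Delta/(2r)$ distinct flats $L_y$.

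Let $E$ be a generic $(d-k)$-flat.
It misses $F$, it meets the distinct flats $L_y$ in distinct points, and it meets the members of $\cH'$ in distinct hyperplanes of $E$.
The point $L_y\cap E$ lies in $H\cap E$ if and only if $y\in H$.
Choosing one point $y$ for each of the flats $L_y$, we see that the resulting pair in $E$ is $K_{r,r}$-free.
It is thus $(n,\Delta/(2r))$-rich, and $|\cH'|\le h_{d-k}(n,\Delta/(2r))$.
\qed
\end{proof}

\begin{lemma}
\label{lem:rich}
Let $d=d_0>d_1>\dots>d_l=0$ be integers with $l\ge1$ and $d_{l-1}\ge2$.
If $(8r)^d\le\Delta\le n$ and $T\colonequals n/\Delta$, then
\[
h_d(n,\Delta)\le O\left(T^l\prod_{i=0}^{l-1}\left(1+T\Delta^{-1/(d_i-1)}\right)^{d_i-d_{i+1}-1}\right).
\]
\end{lemma}

\begin{proof}
We use induction on $l$.
Let $(P,\cH)$ be $(n,\Delta)$-rich with $\cH\ne\emptyset$.
We apply Lemma~\ref{lem:tuples} with $k\colonequals d-d_1$ and $u\colonequals C'(1+T\Delta^{-1/(d-1)})$, where $C'=C'(d,r)\ge1$ is a constant.
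Then $n/u\le\Delta^{d/(d-1)}/C'$, so $C(n/u)^{1-1/d}\le\Delta/(8r)$ if $C'$ is large enough.
As $\Delta\ge8r$, every hyperplane from $\cH$ contains at least $\Delta/(4r)$ of the $O(nu^{k-1})$ sets from $\cQ$.
By averaging, there is a $Q\in\cQ$ such that the set $\cH_Q$ of hyperplanes from $\cH$ containing $Q$ satisfies
\begin{equation}
\label{eq:step}
|\cH|\le O\left(Tu^{k-1}|\cH_Q|\right).
\end{equation}

If $|\cH_Q|<r$, we are done, because all factors in the claimed bound are at least $1$.
Otherwise $\aff(Q)$ contains fewer than $r$ points of $P$, so it is a $(k-1)$-flat by part~\ref{it:type} of Lemma~\ref{lem:tuples}.
This flat lies in at least two hyperplanes, which forces $k<d$.
In particular, this case does not occur for $l=1$, and we have $d-k=d_1\ge2$.
Lemma~\ref{lem:projection} gives $|\cH_Q|\le4rT+h_{d_1}(n,\Delta/(2r))$.
Since $\Delta/(2r)\ge(8r)^{d_1}$, the induction hypothesis for $d_1>\dots>d_l$ yields
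\[
|\cH_Q|\le O\left(T^{l-1}\prod_{i=1}^{l-1}\left(1+T\Delta^{-1/(d_i-1)}\right)^{d_i-d_{i+1}-1}\right),
\]
and we substitute this into~\eqref{eq:step}.
\qed
\end{proof}

To prove Theorem~\ref{thm:high}, set $T\colonequals n^{1/(x+1)}$ and $\Delta\colonequals n/T=T^x$.
By~\eqref{eq:condition}, we have $x\ge1$ and thus $\Delta\ge\sqrt n$, so we may assume $\Delta\ge(8r)^d$.
The bound in Lemma~\ref{lem:rich} is $O(T^y)$, where $y$ is the right-hand side of~\eqref{eq:condition}.
It is therefore $O(n)$.
Replacing $\Delta$ by $2^j\Delta$ decreases this bound at least by the factor $2^{jl}\ge4^j$.
Hence $h_d(n,2^j\Delta)\le O(4^{-j}n)$ for every integer $j\ge0$, the left-hand side being $0$ if $2^j\Delta>n$.
We group the hyperplanes according to the number of points they contain and obtain
\[
f_{d,r}(n,n)\le n\Delta+\sum_{j\ge0}2^{j+1}\Delta\cdot h_d(n,2^j\Delta)\le O(n\Delta)=O\left(n^{2-1/(x+1)}\right).
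\]
This proves Theorem~\ref{thm:high}.

Finally, we derive Corollary~\ref{cor:high}.
Let $k\colonequals\lceil\sqrt d\,\rceil$, $l\colonequals\lceil d/k\rceil$, $d_0\colonequals d$, and $d_i\colonequals(l-i)k$ for $i\in[l]$.
Since $d\ge3$, we have $2\le l\le k=d_{l-1}$, and all differences $d_i-d_{i+1}$ lie in $[k]$.
We verify~\eqref{eq:condition} for $x\colonequals d/\tau+2k$.
If $x\ge d$, then the sum in~\eqref{eq:condition} vanishes and the inequality holds.

Let $x<d$ and define $\xi(z)\colonequals0$ for $z\le x$ and $\xi(z)\colonequals1-x/z$ for $z\ge x$.
This function is nondecreasing with values in $[0,1]$, so the right-hand side of~\eqref{eq:condition} is at most
\[
k+\sum_{i=0}^{l-1}(d_i-d_{i+1})\xi(d_i)\le2k+\int_0^d\xi(z)\,\mathrm dz=2k+d-x-x\ln(d/x).
\]
The last expression equals $x+(d+2k-\psi(x))$, where $\psi(z)\colonequals2z+z\ln(d/z)$.
We have $\psi(d/\tau)=d$ by the definition of $\tau$, and $\psi'(z)=1+\ln(d/z)\ge1$ on $(0,d]$.
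Therefore $\psi(x)\ge d+2k$ and~\eqref{eq:condition} holds.
Corollary~\ref{cor:high} now follows from Theorem~\ref{thm:high}.

\begin{thebibliography}{99}

\bibitem{at}
Azem Adibelli and Istv\'an Tomon.
\newblock Discrepancy of geometric incidences.
\newblock arXiv:2608.28354, 2026.

\bibitem{as}
Roel Apfelbaum and Micha Sharir.
\newblock Large complete bipartite subgraphs in incidence graphs of points and hyperplanes.
\newblock {\em SIAM J. Discrete Math.}, 21(3):707--725, 2007.

\bibitem{bcv}
Martin Balko, Josef Cibulka, and Pavel Valtr.
\newblock Covering lattice points by subspaces and counting point-hyperplane incidences.
\newblock {\em Discrete Comput. Geom.}, 61:325--354, 2019. arXiv:1703.04767.

\bibitem{bhpt}
Imre B\'ar\'any, Gergely Harcos, J\'anos Pach, and G\'abor Tardos.
\newblock Covering lattice points by subspaces.
\newblock {\em Period. Math. Hungar.}, 43(1--2):93--103, 2001.

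\bibitem{bk}
Peter Brass and Christian Knauer.
\newblock On counting point-hyperplane incidences.
\newblock {\em Comput. Geom.}, 25(1--2):13--20, 2003.

\bibitem{bmp}
Peter Brass, William Moser, and J\'anos Pach.
\newblock {\em Research problems in discrete geometry}.
\newblock Springer, New York, 2005.

\bibitem{chazelle}
Bernard Chazelle.
\newblock Cutting hyperplanes for divide-and-conquer.
\newblock {\em Discrete Comput. Geom.}, 9(2):145--158, 1993.

\bibitem{dl}
Zeev Dvir and Shachar Lovett.
\newblock Subspace evasive sets.
\newblock In {\em Proceedings of the 44th ACM Symposium on Theory of Computing}, pages 351--358, 2012.

\bibitem{egs}
Herbert Edelsbrunner, Leonidas Guibas, and Micha Sharir.
\newblock The complexity of many cells in arrangements of planes and related problems.
\newblock {\em Discrete Comput. Geom.}, 5:197--216, 1990.

\bibitem{fpssz}
Jacob Fox, J\'anos Pach, Adam Sheffer, Andrew Suk, and Joshua Zahl.
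\newblock A semi-algebraic version of Zarankiewicz's problem.
\newblock {\em J. Eur. Math. Soc.}, 19(6):1785--1810, 2017.

\bibitem{matousek}
Ji\v{r}\'{\i} Matou\v{s}ek.
\newblock Efficient partition trees.
\newblock {\em Discrete Comput. Geom.}, 8:315--334, 1992.

\bibitem{mst}
Aleksa Milojevi\'c, Benny Sudakov, and Istv\'an Tomon.
\newblock Incidence bounds via extremal graph theory.
\newblock arXiv:2401.06670, 2024.

\bibitem{sheffer}
Adam Sheffer.
\newblock Lower bounds for incidences with hypersurfaces.
\newblock {\em Discrete Anal.}, Paper No.~16, 2016.

\bibitem{st}
Benny Sudakov and Istv\'an Tomon.
\newblock Evasive sets, covering by subspaces, and point-hyperplane incidences.
\newblock {\em Discrete Comput. Geom.}, 72, 2024. arXiv:2207.13077.

\bibitem{szt}
Endre Szemer\'edi and William~T. Trotter, Jr.
\newblock Extremal problems in discrete geometry.
\newblock {\em Combinatorica}, 3(3--4):381--392, 1983.

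\bibitem{zakharov}
Dmitrii Zakharov.
\newblock Upper bounds for Heilbronn's triangle problem in higher dimensions.
\newblock arXiv:2211.15715, 2022.

\end{thebibliography}

\end{document}
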